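\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem*{question}{Question}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title[Lipschitz stability for K\"ahler manifolds]{Lipschitz stability for K\"ahler manifolds with bisectional curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
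Let $M^n$ be a complete K\"ahler manifold with bisectional curvature at least $-1$ whose unit balls have volume at least $v>0$. We prove that $M$ is symplectomorphic to a K\"ahler manifold of bounded geometry by a bi-Lipschitz map, with all bounds depending only on $n$ and $v$. Consequently, Gromov-Hausdorff convergence in this class is Lipschitz stable. Moreover, noncollapsed manifolds with bisectional curvature at least $1$ are uniformly bi-Lipschitz to $\CP^n$, and manifolds with nonnegative bisectional curvature and maximal volume growth are bi-Lipschitz to $\C^n$. The proof uses a second order Harnack inequality for the K\"ahler-Ricci flow.
\end{abstract}

\maketitle

\section{\bf Introduction}

In Riemannian geometry, the rigidity theorems for a lower curvature bound are accompanied by stability theorems. Perelman proved that a convergent noncollapsing sequence of compact manifolds with sectional curvature bounded below is eventually homeomorphic to its Gromov-Hausdorff limit. He also claimed that the homeomorphisms can be taken bi-Lipschitz, but did not publish a proof (cf. \cite{K}, \cite{KLP}). In this paper we prove a Lipschitz stability theorem for K\"ahler manifolds, assuming a lower bound only on the bisectional curvature.

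\begin{definition}\cite{LW}\cite{TY}
A K\"ahler manifold $(M,g,J)$ satisfies $BK\geq K$ if
$$R(X,\bar X,Y,\bar Y)\geq K\left(|X|^2|Y|^2+|\langle X,\bar Y\rangle|^2\right)\quad\text{for all }X,Y\in T^{1,0}M.$$
\end{definition}

We write $\omega$ for the K\"ahler form, and normalize the Fubini-Study metric $g_{FS}$ so that equality holds with $K=1$. For $v>0$, let $\cK(n,v)$ be the class of complete connected K\"ahler manifolds of complex dimension $n$ with $BK\geq-1$ and $\vol B(x,1)\geq v$ for all $x$.

Suppose first that $BK\geq1$. Then $M$ is biholomorphic to $\CP^n$ by Mori \cite{Mor} and Siu-Yau \cite{SY}. Li-Wang \cite{LW} showed that its volume and diameter are at most those of $g_{FS}$, and that maximal volume characterizes $g_{FS}$. So does maximal diameter. This was proved by Tam-Yu \cite{TY} under an assumption on submanifolds, by Liu-Yuan \cite{LY} when $\vol(M)>2^{-n}\vol(\CP^n)$, and by Datar-Seshadri \cite{DS} in general. Almost maximal volume implies Gromov-Hausdorff closeness to $\CP^n$, even under a Ricci lower bound \cite{Z}\cite{DSS}. These results say little about metrics which are far from extremal, or about the geometry at small scales. This leads to the following

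\begin{question}
Are all K\"ahler manifolds with $BK\geq1$ and a given lower volume bound uniformly bi-Lipschitz to $\CP^n$? More generally, does Lipschitz stability hold in $\cK(n,v)$?
\end{question}

\begin{remark}
Holomorphic maps do not suffice, as one sees by smoothing the cone $|z|^{2\beta-2}|dz|^2$, $0<\beta<1$. Stability fails under a Ricci lower bound, since rescaled Eguchi-Hanson metrics converge to $\C^2/\{\pm1\}$. Note also that for $n\geq2$ a lower bound for $BK$ gives no lower bound for the sectional curvature, so Alexandrov geometry does not apply.
\end{remark}

Limits of manifolds in $\cK(n,v)$ were first studied by Liu \cite{L1}, who showed that they are homeomorphic to normal complex spaces. By Bamler, Cabezas-Rivas and Wilking \cite{BCW} and Lee-Tam \cite{LT}, they are complex manifolds, and the limit distance is locally bi-H\"older to a smooth one; see also Lott \cite{Lo}. Lipschitz control is known when $n=1$, by the theory of surfaces of bounded integral curvature (cf. Bonk-Lang \cite{BL}). In higher dimensions, the recent preprint \cite{O} gives bi-Lipschitz charts near the regular points of noncollapsed RCD spaces. Our first result is global, and it does not require balls to be close to Euclidean.

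\begin{theorem}\label{main}
There are constants $L=L(n,v)$ and $C_k=C_k(n,v)$ with the following property. For every $(M,g,J)\in\cK(n,v)$ there are a complete K\"ahler metric $\tilde g$ on $(M,J)$, with K\"ahler form $\tilde\omega$, and a diffeomorphism $\psi$ of $M$ such that
$$\psi^*\tilde\omega=\omega,\qquad L^{-1}g\leq\psi^*\tilde g\leq Lg,$$
$$\inj(\tilde g)\geq L^{-1},\qquad|\tilde\nabla^k\Rm(\tilde g)|\leq C_k\quad\text{for all }k\geq0.$$
\end{theorem}

This answers both parts of the question.

\begin{theorem}\label{stab}
Let $X$ be the pointed Gromov-Hausdorff limit of a sequence $M_i\in\cK(n,v)$. Then $X$ is bi-Lipschitz to a smooth complete K\"ahler manifold, and every tangent cone of $X$ is bi-Lipschitz to $\C^n$. If $X$ is compact, then for large $i$ there are bi-Lipschitz homeomorphisms $M_i\to X$ which are $o(1)$-Gromov-Hausdorff approximations. All the bi-Lipschitz constants depend only on $n$ and $v$.
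\end{theorem}

\begin{theorem}\label{model}
Let $(M^n,g,J)$ be a complete connected K\"ahler manifold.

\emph{(a)} Suppose $BK\geq1$ and $\vol(M)=\lambda^n\vol(\CP^n)$ with $\lambda\geq\lambda_0>0$. Then there is a diffeomorphism $F:M\to\CP^n$ such that
$$F^*(\lambda\omega_{FS})=\omega,\qquad L^{-1}g\leq F^*g_{FS}\leq Lg,$$
where $L=L(n,\lambda_0)$. Moreover, $L(n,\lambda_0)\to1$ as $\lambda_0\to1$.

\emph{(b)} Suppose $BK\geq0$ and $\vol B(p,r)\geq vr^{2n}$ for some $p$, some $v>0$ and all $r>0$. Then there is a diffeomorphism $F:M\to\C^n$ such that
$$F^*\omega_{\C^n}=\omega,\qquad L^{-1}g\leq F^*g_{\C^n}\leq Lg,$$
where $L=L(n,v)$.
\end{theorem}

\begin{remark}
Part (a) is a metric counterpart of the Frankel conjecture. Part (b) is a metric counterpart of Yau's uniformization conjecture in the case of maximal volume growth, where the biholomorphism was obtained by Liu \cite{L2}.
\end{remark}

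Let us describe the proof. We run the K\"ahler-Ricci flow $g(t)$ of \cite{BCW}\cite{LT}. The identity map from $g$ to $g(t)$ is not uniformly bi-Lipschitz, so we move the points. The forms $\tilde\omega(t)=\omega(t)+t\Ric(\omega(t))$ are K\"ahler, and $\partial_t\tilde\omega=\ddb(tR)$. Thus Moser's method \cite{Mos} gives a locally computed vector field whose flow $\psi_t$ satisfies $\psi_t^*\tilde\omega(t)=\omega$. (Flows driven by a parabolic equation were used to construct Lipschitz maps by Kim-Milman \cite{KM} and, for the Ricci flow on $S^2$, by Serres \cite{Se}.) The main term in the distortion of $\psi_t$ is the integral of $t^2|\nabla_i\nabla_jR|$ with respect to $dt/t$. By Cao's Harnack inequality \cite{C}, $tR$ is essentially monotone along the trajectories, and the defect $t\partial_t(tR)$ has bounded integral. The difficulty is that the natural bound for $t^2|\nabla_i\nabla_jR|$ is the square root of the defect, whose integral is not controlled.

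To obtain a linear bound, we regard the parabolic rescalings of the flow as a family over a complex parameter. We show that the curvature tensor of this family has almost nonnegative bisectional curvature. This contains Cao's inequality, and it also gives a Harnack inequality for the defect itself. The second Bianchi identity then yields a damped ordinary differential equation for $t^2\nabla_i\nabla_jR$ whose forcing term is linear in the defect. The interpretation of Harnack expressions as space-time curvature is due to Chow-Chu \cite{CC}, and was developed in \cite{Br}\cite{CT}. Families of K\"ahler-Ricci flows over a complex base were studied by Berman \cite{Be}.

\section{\bf Proof of Theorem \ref{main}}

We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ and $R=g^{i\bar j}R_{i\bar j}$. The K\"ahler-Ricci flow is $\partial_tg_{i\bar j}=-R_{i\bar j}$. We start from a known existence result.

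\begin{lemma}\label{exist}
There are positive constants $A,K,T$ depending only on $n,v$ such that every $(M,g,J)\in\cK(n,v)$ is the initial value of a complete K\"ahler-Ricci flow, smooth on $M\times[0,T)$, which for $0<t<T$ satisfies
\begin{equation}\label{hyp}
|\Rm|\leq\frac At,\qquad\inj\geq\sqrt{\frac tA},\qquad BK\geq-K,\qquad(n+1)Kt\leq\frac14.
\end{equation}
\end{lemma}

\begin{proof}
For compact $M$ this is Theorem 2 of \cite{BCW}, together with the injectivity radius estimate in \cite[Section 2]{LT}. For noncompact $M$, a flow with the first two bounds is given by Theorem 1.2 (II) of \cite{LT}. Let $\ell(x,t)\geq0$ be the least number with $BK\geq-\ell$ at $(x,t)$. By \cite[Section 2]{BCW}, $(\partial_t-\Delta)\ell\leq R\ell+C(n)\ell^2$ in the barrier sense. Hochard's local maximum principle \cite[Lemma 2.2]{LT} says that, on a flow with the first two bounds and an initial Ricci lower bound, such a function is uniformly bounded if $\ell\leq1$ initially and $\ell\leq C/t$. This gives $K$. The last condition is achieved by decreasing $T$.
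\end{proof}

Until the end of Proposition \ref{dist}, $g(t)$ is any complete flow, smooth on $M\times[0,T)$, which satisfies (\ref{hyp}). We allow $K=0$ and $T=\infty$. Positive constants $c,C,C_k$ depend only on $n$ and $A$ (and $k$). Shi's estimates \cite{Sh} and the distance distortion estimate \cite{ST} give
\begin{equation}\label{shi}
|\nabla^k\Rm|\leq C_kt^{-1-k/2},\qquad d_{g(0)}\leq d_{g(t)}+C\sqrt t.
\end{equation}

On a holomorphic coordinate ball choose $\Phi(z,t)$ with $\Phi_{i\bar j}=g_{i\bar j}$ and $\partial_t\Phi=\log\det g$. For a complex number $w=z^0$ near $1$, put
$$t'=t/|w|^2,\qquad\Psi(z,w,t)=|w|^2\Phi(z,t').$$
The indices $a,b,c,d$ run from $0$ to $n$, and all other tensor indices run from $1$ to $n$. Subscripts on functions denote partial derivatives, and $\Psi^{p\bar q}$ is the inverse of the $n\times n$ matrix $\Psi_{p\bar q}$. Note that $\partial_t\Psi=\log\det(\Psi_{p\bar q})-n\log|w|^2$. Define
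\begin{gather*}
\Gamma^p_{ac}=\Psi^{p\bar q}\Psi_{ac\bar q},\qquad\Gamma^0_{ac}=0,\qquad
\cR_{a\bar bc\bar d}=-\Psi_{a\bar bc\bar d}+\Psi^{p\bar q}\Psi_{ac\bar q}\Psi_{\bar b\bar dp},\\
\rho_{a\bar b}=\Psi^{p\bar q}\cR_{a\bar bp\bar q}=-\partial_t\Psi_{a\bar b},\qquad\rho_a^p=\Psi^{p\bar q}\rho_{a\bar q}.
\end{gather*}
The inverse of the K\"ahler metric $G_N=\ddb(\Psi+N|w|^2)$ tends, as $N\to\infty$, to $\Psi^{p\bar q}$ extended by zero. Hence $\Gamma$, $\cR$ and $\rho$ are the smooth local limits of the Christoffel symbols, curvature and Ricci curvature of $G_N$. In particular, $\cR$ has the symmetries of a K\"ahler curvature tensor, and it satisfies the second Bianchi identity for the connection $D$ defined by $\Gamma$.

Since $\partial_t^2\Phi=-R$, we have $\Psi_w=\bar w(\Phi-t'\dot\Phi)$ and $\Psi_{ww}=-(\bar w/w)t'^2R$, with the right sides evaluated at time $t'$. Therefore
$$\Gamma^p_{0i}=w^{-1}(\delta_i^p+t'R_i^p),\qquad\Gamma^p_{00}=-w^{-2}t'^2\nabla^pR.$$
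Using $\cR_{a\bar bc\bar q}=-\Psi_{p\bar q}\partial_{\bar b}\Gamma^p_{ac}$, and the formula for $\Psi_{ww}$ for the last component, we find at $w=1$
\begin{equation}\label{table}
\begin{aligned}
\cR_{i\bar jk\bar l}&=R_{i\bar jk\bar l},&\cR_{i\bar j0\bar0}&=tg_{p\bar j}\partial_t(tR_i^p),\\
\cR_{i\bar jk\bar0}&=-t\nabla_kR_{i\bar j},&\cR_{0\bar j0\bar0}&=-tg_{p\bar j}\partial_t(t^2\nabla^pR),\\
\cR_{i\bar0k\bar0}&=t^2\nabla_i\nabla_kR,\qquad&\cR_{0\bar00\bar0}&=t^2\partial_t^2(t^2R)+t^4|\partial R|^2,
\end{aligned}
\end{equation}
\begin{equation}\label{rho}
\rho_{i\bar j}=R_{i\bar j},\qquad\rho_{i\bar0}=-t\nabla_iR,\qquad\rho_{0\bar0}=t\partial_t(tR).
\end{equation}

From now on everything is evaluated at $w=1$. The formulas show that $\cR$, $\rho$ and $D$ are globally defined on the bundle $E=T^{1,0}M\oplus\C e_0$, where $e_0=\partial_w$. We extend $D$ to a connection over $M\times[0,T)$ by
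$$D_t\xi=\partial_t\xi-\tfrac12\rho^\sharp\xi,\qquad\rho^\sharp\xi=\xi^a\rho_a^p\partial_p.$$
The form $dw$ is parallel. On its kernel $T^{1,0}M$, $D$ is the Levi-Civita connection and $D_t$ preserves the metric. Without a subscript, $D$ denotes the derivative in all directions tangent to $M$. Put
$$\Box=D_t-\Delta,\qquad\Delta=\tfrac12g^{p\bar q}(D_pD_{\bar q}+D_{\bar q}D_p),\qquad H_{ij}=t^2\nabla_i\nabla_jR.$$

\begin{lemma}\label{ident}
In a unitary frame of $T^{1,0}M$,
\begin{gather}
\Box\cR_{a\bar bc\bar d}=Q(\cR)_{a\bar bc\bar d}:=\cR_{a\bar bp\bar q}\cR_{q\bar pc\bar d}+\cR_{a\bar dp\bar q}\cR_{q\bar pc\bar b}-\cR_{a\bar pc\bar q}\cR_{p\bar bq\bar d},\label{evol}\\
\cR_{a\bar bc\bar0}=-tD_c\rho_{a\bar b},\qquad\cR_{a\bar b0\bar0}=t^2D_t\rho_{a\bar b}+t\rho_{a\bar b},\label{sol}\\
[D_t,D_p]\xi=-\tfrac12(D_p\rho^\sharp)\xi,\qquad[D_t,D_{\bar p}]\xi=\tfrac12(D_{\bar p}\rho^\sharp)\xi,\label{comm}\\
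tD_tH_{ij}+H_{ij}+\tfrac t2(R_i^pH_{pj}+R_j^pH_{ip})=-D_i\cR_{0\bar0j\bar0}.\label{ode}
\end{gather}
Here (\ref{comm}) gives the mixed components of the curvature of $D$ on $E$.
\end{lemma}

\begin{proof}
As $N\to\infty$, $\partial_tG_N+\Ric(G_N)\to0$ smoothly. Thus (\ref{evol}) is the limit of the usual evolution equation of the curvature tensor under the K\"ahler-Ricci flow. In the same way $\partial_t\Gamma^q_{pc}=-D_p\rho_c^q$, which gives (\ref{comm}).

Let $f=-\partial_t\Psi$, so that $f_{a\bar b}=\rho_{a\bar b}$. By the definition of $\Psi$,
$$w\Psi_w=\Psi+tf,\qquad wf_w=-t\partial_tf.$$
Differentiating the first identity, we get
$$\Gamma^p_{0a}=\delta_a^p+t\rho_a^p,\qquad\Psi_{0a\bar b\bar d}=\delta_a^p\Psi_{p\bar b\bar d}+tf_{a\bar b\bar d}.$$
Hence $\cR_{a\bar b0\bar d}=-t(f_{a\bar b\bar d}-\rho_a^p\Psi_{p\bar b\bar d})=-tD_{\bar d}\rho_{a\bar b}$, the conjugate of the first formula in (\ref{sol}). Differentiating the second identity, we get
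$$D_0\rho_{a\bar b}=f_{0a\bar b}-\Gamma^p_{0a}\rho_{p\bar b}=-t\partial_t\rho_{a\bar b}-\rho_{a\bar b}-t\rho_a^p\rho_{p\bar b}=-tD_t\rho_{a\bar b}-\rho_{a\bar b}.$$
So the second formula in (\ref{sol}) is the case $c=0$ of the first.

Finally, for general $w$ we have $\cR_{i\bar0j\bar0}=(w/\bar w)H_{ij}(z,t')$. Therefore
$$D_0\cR_{i\bar0j\bar0}=H_{ij}-t\partial_tH_{ij}-\Gamma^p_{0i}H_{pj}-\Gamma^p_{0j}H_{ip}.$$
This is the negative of the left side of (\ref{ode}), and it equals $D_i\cR_{0\bar0j\bar0}$ by the Bianchi identity.
\end{proof}

For $t>0$ we measure tensors on $E$ with the Hermitian metric $h=g(t)+t|dw|^2$. This is compatible with parabolic rescaling. The next proposition is the second order Harnack inequality.

\begin{prop}\label{harnack}
There is $\delta=\delta(n,A)>0$ such that for all $\xi,\eta\in E$,
$$\cR(\xi,\bar\xi,\eta,\bar\eta)\geq-C(Kt)^\delta t^{-1}|\xi|^2|\eta|^2.$$
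\end{prop}

\begin{proof}
We first check that Mok's null vector argument \cite{Mok} applies on $E$. Let $S$ be a tensor on $E$ with the K\"ahler symmetries and nonnegative bisectional curvature, and suppose $S(\xi,\bar\xi,\eta,\bar\eta)=0$. Consider the $n\times n$ matrices $\alpha=(S_{p\bar q\eta\bar\eta})$, $\beta=(S_{\xi\bar\xi p\bar q})$ and $\zeta=(S_{p\bar\xi q\bar\eta})$. The last one is symmetric. For $X,Y\in T^{1,0}M$, average the second variations at $(\xi,\eta)$ in the directions $(X,Y)$ and $(\sqrt{-1}X,-\sqrt{-1}Y)$. This gives $\alpha(X,\bar X)+\beta(Y,\bar Y)+2\operatorname{Re}\zeta(X,Y)\geq0$. Hence
$$\begin{pmatrix}\alpha&\zeta\\\bar\zeta&\bar\beta\end{pmatrix}\geq0,\qquad\begin{pmatrix}\beta&-\zeta\\-\bar\zeta&\bar\alpha\end{pmatrix}\geq0.$$
The trace of the product is nonnegative, so $\tr(\alpha\beta)\geq|\zeta|^2$, and
\begin{equation}\label{null}
Q(S)(\xi,\bar\xi,\eta,\bar\eta)=\tr(\alpha\beta)+\sum|S_{\xi\bar\eta p\bar q}|^2-|\zeta|^2\geq0.
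\end{equation}

Fix $0<s<T'<T$. Let $\cR^s,D^s,\Box^s$ be the objects attached to the flow restarted at time $s$. At time $t\in[s,T']$ they are given by the formulas above, with each explicit factor $t$ replaced by $t-s$. We keep the metric $h$ unchanged. By (\ref{shi}) and (\ref{table}),
\begin{equation}\label{restart}
|\cR^s|+|D^sh|^2+|\Box^sh|\leq C/t,\qquad|\cR^s-\cR|\leq Cs/t^2.
\end{equation}
At $t=s$, all components of $\cR^s$ with an index $0$ or $\bar0$ vanish. So $\cR^s(\xi,\bar\xi,\eta,\bar\eta)\geq-2K|\xi|^2|\eta|^2$ at that time.

Since the geometry is bounded on $[s,T']$, there is a smooth proper function $\chi\geq0$ on $M$ whose gradient and Hessian are bounded on this interval. Put $I_{a\bar bc\bar d}=h_{a\bar b}h_{c\bar d}+h_{a\bar d}h_{c\bar b}$ and
$$S=\cR^s+\varphi I,\qquad\varphi=(2K+\sigma)(1+\sigma\chi)(t/s)^\Lambda.$$
Here $\sigma>0$ is so small that $\sigma|\nabla\chi|\leq t^{-1/2}$ and $\sigma|\Delta\chi|\leq t^{-1}$. The bisectional curvature of $S$ is positive at $t=s$ and outside a compact set. If it is not always positive, it vanishes for a first time at some point, on unit vectors $\xi,\eta$. There $\varphi\leq C/t$, so $|Q(S)-Q(\cR^s)|\leq C\varphi/t$. Extend $\xi,\eta$ by $D^s$-parallel transport along radial geodesics and in time. By (\ref{evol}), (\ref{null}) and (\ref{restart}),
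$$0\geq(\Box^sS)(\xi,\bar\xi,\eta,\bar\eta)\geq(\Lambda-C)\varphi/t.$$
This is a contradiction if $\Lambda=\Lambda(n,A)$ is large. Letting $\sigma\to0$, we obtain for unit vectors
$$\cR(\xi,\bar\xi,\eta,\bar\eta)\geq-4K(t/s)^\Lambda-Cs/t^2.$$
If $K=0$, let $s\to0$. Otherwise take $s=t(Kt)^\delta$ with $\delta=1/(\Lambda+1)$.
\end{proof}

\begin{remark}
When $K=0$, the case $\eta\in T^{1,0}M$ is Cao's matrix inequality \cite{C}. We shall need the case where both vectors have an $e_0$ component. For example, $\xi=\eta=e_0$ gives $\partial_t^2(t^2R)+t^2|\partial R|^2\geq0$.
\end{remark}

Next we construct the diffeomorphisms. Let
$$\tilde g_{i\bar j}=g_{i\bar j}+tR_{i\bar j},\qquad V^p=-\tfrac t2\tilde g^{p\bar q}\partial_{\bar q}R.$$
By (\ref{hyp}), $\tilde g(t)$ is a K\"ahler metric with $\frac34g(t)\leq\tilde g(t)\leq Cg(t)$. We call an integral curve $\gamma(t)$ of the real vector field $V+\bar V$ a \emph{trajectory}. Since $|V|\leq Ct^{-1/2}$, trajectories exist on $(0,T)$. By (\ref{shi}), $\gamma([t/2,t])$ has $g(0)$-diameter at most $C\sqrt t$. Thus $\gamma$ converges as $t\to0$. Since $V$ is smooth on $M\times[0,T)$, it generates diffeomorphisms $\psi_t$ of $M$ with $\psi_0=\mathrm{id}$. We have
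$$\partial_t\tilde\omega=\ddb(tR)=-d(\iota_{V+\bar V}\tilde\omega),$$
and therefore
\begin{equation}\label{moser}
\psi_t^*\tilde\omega(t)=\omega(0).
\end{equation}

Define the scale invariant defect
$$\eps(x,t)=|\rho_{0\bar0}(x,t)|+(Kt)^\delta.$$

\begin{lemma}\label{sum}
For every trajectory $\gamma$ and $\tau<T$,
$$\int_0^\tau\eps(\gamma(t),t)\frac{dt}t\leq C\left(\tau|R(\gamma(\tau),\tau)|+(K\tau)^\delta\right).$$
\end{lemma}

\begin{proof}
Let $b=t^3|\partial R|^2_{\tilde g}$. Along $\gamma$ we have $t\frac d{dt}(tR)=\rho_{0\bar0}-b$. Since $t\Ric\leq Cg$, there is $\theta=\theta(n,A)\in(0,1)$ with $t\Ric\leq\theta\tilde g$. The vector $Y=-2tV$ satisfies $|Y|^2_{\tilde g}=tb\leq Ct$. Take the trace in Proposition \ref{harnack} with $\xi=e_0+Y$. By (\ref{rho}),
$$-C(Kt)^\delta\leq\rho(\xi,\bar\xi)=\rho_{0\bar0}-2b+\Ric(Y,\bar Y)\leq\rho_{0\bar0}-(2-\theta)b.$$
In particular $\rho_{0\bar0}\geq-C(Kt)^\delta$, and
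$$t\frac d{dt}(tR)\geq\frac{1-\theta}{2-\theta}\rho_{0\bar0}-C(Kt)^\delta\geq c\eps-C(Kt)^\delta.$$
Now integrate with respect to $dt/t$, noting that $tR=0$ at $t=0$.
\end{proof}

For $\xi\in E$ we abbreviate $\cR(\xi)=\cR(\xi,\cdot,\cdot,\cdot)$ and $\cR(\xi,\bar\xi)=\cR(\xi,\bar\xi,\cdot,\cdot)$, and similarly for $D\cR$. The second inequality below is the linear estimate on which the theorem depends. We state it at time $1$, to which any time can be rescaled.

\begin{prop}\label{key}
Suppose $T>2$. Let $\gamma$ be a trajectory and $\eps=\eps(\gamma(2),2)$. Then at $(\gamma(1),1)$,
$$|\cR(e_0)|+|(D\cR)(e_0)|\leq C\sqrt\eps,\qquad|(D\cR)(e_0,\bar e_0)|\leq C\eps.$$
\end{prop}

\begin{proof}
The left sides are bounded by (\ref{shi}), so we may assume that $\eps$ is smaller than a constant depending on $n,A$. Choose normal coordinates $y$ for $g(2)$ centered at $\gamma(2)$. For some $r=r(n,A)$, the metrics $g(t)$ are uniformly equivalent to the Euclidean metric on $\{|y|<r\}\times[\frac12,2]$. On this set $g$, $\cR$, $V$ and the coefficients of $D$ are bounded together with all their derivatives. Put
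$$P_k=\{|y|<r/k\}\times(1-1/k,1],\qquad k=2,3,4.$$

Consider the straight segments from $(0,2)$ to the points $(y,\frac12)$ with $|y|<r$, parametrized by $t$. They cover $P_2$. Let $e$ be the section of $E$ obtained by $D$-parallel transport of $e_0$ from $(0,2)$ along these segments. Then $dw(e)=1$ and $|e|\leq C$.

\begin{claim}\label{c1}
On each segment, $\int_{1/2}^2\left(|\cR(e)|^2+|\cR(e,\bar e)|\right)dt\leq C\eps$. The same bound holds for the integral over $P_2$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c1}.} By Proposition \ref{harnack}, $S=\cR+C\eps I$ has nonnegative bisectional curvature for $\frac12\leq t\leq2$. Let $m$ be the largest eigenvalue of the nonnegative Hermitian form $S(e,\bar e)$ on $E$, and let $Z$ be its trace over $T^{1,0}M$. Put $u=\rho(e,\bar e)+C'\eps$, with $C'$ so large that $u\geq Z+\eps$.

Write the spatial velocity of the segment as $X+\bar X$ with $X\in T^{1,0}M$, and let $\eta=e_0-tX$. Since $|X|\leq C$, we have $m\leq C(Z+S(e,\bar e,\eta,\bar\eta))$. As $e$ is parallel, (\ref{sol}) gives
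\begin{align*}
\frac{du}{dt}&=\big((D_t+D_X+D_{\bar X})\rho\big)(e,\bar e)\\
&=t^{-2}\cR(e,\bar e,\eta,\bar\eta)-\cR(e,\bar e,X,\bar X)-t^{-1}\rho(e,\bar e)\ \geq\ cm-Cu.
\end{align*}
Since $u\geq0$ and $u(2)\leq C\eps$, we conclude that $\int m\,dt\leq C\eps$.

For unit vectors $\xi,\xi'\in E$, the Cauchy-Schwarz inequality gives
$$|S(e,\bar\xi,\xi',\bar\xi')|^2\leq S(e,\bar e,\xi',\bar\xi')\,S(\xi,\bar\xi,\xi',\bar\xi')\leq Cm.$$
Polarizing in $\xi'$, we get $|\cR(e)|^2+|\cR(e,\bar e)|\leq C(m+\eps)$. This proves the first assertion. The second follows by integrating over the segments, because $P_2$ stays away from their common vertex.
\medskip

\begin{claim}\label{c2}
On $P_2$ we have $|De|+|D_te|\leq C\sqrt\eps$. Moreover, $|y(\gamma(1))|\leq C\sqrt\eps$, and $|e-e_0|\leq C\sqrt\eps$ at $(\gamma(1),1)$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c2}.} Let $\Omega$ be the curvature of $D$ on $E$ over space-time. Its spatial part is given by $\cR$, and its mixed part by (\ref{comm}). By (\ref{sol}) and its conjugate, $\Omega e$ is a linear expression in $\cR(e)$ with smooth bounded coefficients. The derivative of a radially parallel section is the integral, along the segment, of the parallel transport of $\Omega e$ evaluated on the velocity and the variation field. Hence
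$$|De|+|D_te|\leq C\int|\cR(e)|\,dt\leq C\sqrt\eps.$$

On the segment $y=0$, the difference $Y=e-e_0$ satisfies $D_tY=\frac12\rho^\sharp(e-Y)$ and $Y(2)=0$. Claim \ref{c1} and Gronwall's inequality give $|Y|\leq C\sqrt\eps$ there. By (\ref{rho}), $|V|\leq C|\cR(e_0)|\leq C(|\cR(e)|+|Y|)$, so $\int_1^2|V(0,t)|\,dt\leq C\sqrt\eps$. Since $V$ is uniformly Lipschitz in $y$ and $y(\gamma(2))=0$, Gronwall's inequality gives $|y(\gamma(t))|\leq C\sqrt\eps$ for $1\leq t\leq2$. The last assertion follows because $|D(e-e_0)|\leq C$ on $P_2$.
\medskip

In particular $(\gamma(1),1)\in P_4$. We shall use the following interior estimate. If a tensor $W$ solves a linear system $\Box W=a*DW+b*W+f$ on $P_k$, where $k=2$ or $3$ and $|a|+|b|\leq C$, then
\begin{equation}\label{interior}
\sup_{P_{k+1}}(|W|+|DW|)\leq C\Big(\|W\|_{L^1(P_k)}+\sup_{P_k}|f|\Big).
\end{equation}
Indeed, the principal part is scalar, and $(\partial_t-\Delta)|W|^2\leq C|W|^2+C|f|^2$. The local maximum principle with exponent $\frac12$ bounds $|W|$ on an intermediate cylinder. The interior $L^p$ estimates then bound $|DW|$ (see \cite{Lie}).

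\begin{claim}\label{c3}
There is a section $\hat e$ of $E$ on $P_2$ such that $\Box\hat e=0$ and, on $P_3$,
$$|\hat e-e|+|D\hat e|+|\cR(\hat e)|+|(D\cR)(\hat e)|\leq C\sqrt\eps.$$
\end{claim}

\noindent\emph{Proof of Claim \ref{c3}.} Since $dw(e)=1$, the derivatives $De$ and $D_te$ take values in $T^{1,0}M$. Let $U$ be the section of $T^{1,0}M$ which solves $\Box U=-D_te+\Delta e$ on $P_2$ with zero initial and lateral data. Put $\hat e=e+U$. Pair the equation with $U$, and integrate by parts in the terms $\Delta U$ and $\Delta e$. By Claim \ref{c2},
\begin{equation}\label{energy}
\sup_t\int_{|y|<r/2}|U|^2+\int_{P_2}|DU|^2\leq C\eps.
\end{equation}
Together with Claims \ref{c1} and \ref{c2}, this shows that the pair $W=(D\hat e,\cR(\hat e))$ satisfies $\|W\|_{L^2(P_2)}\leq C\sqrt\eps$.

This pair solves a homogeneous linear system. Commuting derivatives in $\Box\hat e=0$, we see that $\Box(D\hat e)$ is a linear expression in $\Omega\hat e$, $D(\Omega\hat e)$ and $D\hat e$. As in Claim \ref{c2}, $\Omega\hat e$ is linear in $\cR(\hat e)$. Also, by (\ref{evol}),
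$$\Box(\cR(\hat e))=\cR*\cR(\hat e)+D\cR*D\hat e.$$
All coefficients are bounded. So (\ref{interior}) gives $|W|+|DW|\leq C\sqrt\eps$ on $P_3$. This bounds $(D\cR)(\hat e)=D(\cR(\hat e))-\cR(D\hat e)$ as well. Finally $|DU|\leq|D\hat e|+|De|\leq C\sqrt\eps$ on $P_3$, and then (\ref{energy}) gives $|U|\leq C\sqrt\eps$.
\medskip

Now let $G=\cR(\hat e,\bar{\hat e})$. By Claim \ref{c3},
$$G-\cR(e,\bar e)=\cR(U,\bar{\hat e},\cdot,\cdot)+\cR(\hat e,\bar U,\cdot,\cdot)-\cR(U,\bar U)$$
is $O(\eps)$ on $P_3$. Hence $\|G\|_{L^1(P_3)}\leq C\eps$ by Claim \ref{c1}. We compute $\Box G$ from (\ref{evol}) and $\Box\hat e=0$. The first term of $Q(\cR)(\hat e,\bar{\hat e})$ is linear in $G$. The other two are products of $\cR(\hat e)$ with its conjugate. The terms in which a derivative falls on $\hat e$ or its conjugate are bounded by $C|D\hat e|(|(D\cR)(\hat e)|+|D\hat e|)$. Therefore
$$\Box G=\cR*G+O(\eps)\quad\text{on }P_3.$$
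By (\ref{interior}), $|DG|\leq C\eps$ on $P_4$, and so
$$|(D\cR)(\hat e,\bar{\hat e})|\leq|DG|+C|D\hat e||\cR(\hat e)|\leq C\eps.$$
At $(\gamma(1),1)$ we have $|e_0-\hat e|\leq C\sqrt\eps$ by Claims \ref{c2} and \ref{c3}. Substituting $e_0=\hat e+(e_0-\hat e)$ and using Claim \ref{c3} for the cross terms, we obtain both inequalities of the proposition.
\end{proof}

\begin{prop}\label{dist}
Let $g_t=\psi_t^*\tilde g(t)$. If $2\tau<T$, then
$$e^{-C\Theta}g(0)\leq g_\tau\leq e^{C\Theta}g(0),\qquad\Theta=\tau\sup_M|R(\cdot,2\tau)|+(K\tau)^\delta.$$
\end{prop}

\begin{proof}
Fix a trajectory $\gamma$ and put $\eps_2(t)=\eps(\gamma(2t),2t)$ for $t\leq\tau$. By Lemma \ref{sum},
\begin{equation}\label{e2}
\int_0^\tau\eps_2\frac{dt}t\leq C\Theta.
\end{equation}
By (\ref{table}), at time $1$ the tensors $\nabla\Ric$, $V$ and $\nabla H$ are bounded by $C(|\cR(e_0)|+|(D\cR)(e_0)|)$. Rescaling Proposition \ref{key}, we find at $(\gamma(t),t)$
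\begin{equation}\label{small}
t^{3/2}|\nabla\Ric|+t^{1/2}|V|+t^{1/2}|\nabla H|\leq C\sqrt{\eps_2},\qquad|D_i\cR_{0\bar0j\bar0}|_g\leq C\eps_2.
\end{equation}
Along $\gamma$, the derivative of $H$ is $D_tH+\nabla_{V+\bar V}H$, and $t|\nabla_{V+\bar V}H|\leq C\eps_2$. Since $t\Ric\geq-\frac14g$, equation (\ref{ode}) yields, for almost every $t$,
$$t\frac d{dt}|H|\leq-\frac34|H|+C\eps_2.$$
As $H=0$ at $t=0$, integration and (\ref{e2}) give
\begin{equation}\label{H}
\int_0^\tau|H|(\gamma(t),t)\frac{dt}t\leq C\Theta.
\end{equation}

The field $V+\bar V$ is $-\frac12$ times the $\tilde g$-gradient of $tR$, so $\mathcal L_{V+\bar V}\tilde g=-\tilde\nabla^2(tR)$. The $(1,1)$ part of this tensor cancels $\partial_t\tilde g$. Thus $-\partial_tg_t$ is the pullback by $\psi_t$ of the sum of
\begin{equation}\label{speed}
\tilde\nabla_i\tilde\nabla_j(tR)=t^{-1}H_{ij}-t^2\tilde g^{p\bar q}\nabla_iR_{j\bar q}\nabla_pR
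\end{equation}
and its conjugate. By (\ref{small}), $|\partial_tg_t|_{g_t}\leq C(|H|+\eps_2)/t$ at the point $\gamma(0)$. The proposition follows from (\ref{e2}) and (\ref{H}).
\end{proof}

To finish the proof of Theorem \ref{main}, take the flow of Lemma \ref{exist}, and let $\tau=T/4$, $\psi=\psi_\tau$ and $\tilde g=\tilde g(\tau)$. Since $\Theta\leq C$, the assertions about $\psi$ follow from (\ref{moser}) and Proposition \ref{dist}. The metric $\tilde g$ is uniformly equivalent to $g(\tau)$, and its covariant derivatives with respect to $g(\tau)$ are bounded by (\ref{shi}). This bounds the curvature of $\tilde g$ and its derivatives, and gives a lower bound for the volume of its unit balls. The injectivity radius bound follows from \cite{CGT}. \qed

\section{\bf Proofs of Theorems \ref{stab} and \ref{model}}

\begin{proof}[Proof of Theorem \ref{stab}]
Let $p_i$ be the base points, and let $\tilde g_i,\psi_i$ be given by Theorem \ref{main}. By Cheeger-Gromov compactness, a subsequence of $(M_i,\tilde g_i,J_i,\psi_i(p_i))$ converges smoothly to a complete K\"ahler manifold $Y$. The maps $\psi_i:(M_i,g_i)\to(M_i,\tilde g_i)$ and their inverses are $\sqrt L$-Lipschitz. By the Arzel\`a-Ascoli theorem, a further subsequence converges to a $\sqrt L$-bi-Lipschitz homeomorphism $\psi:X\to Y$. Blowing up $\psi$ at $x\in X$, we see that each tangent cone at $x$ is $\sqrt L$-bi-Lipschitz to $T_{\psi(x)}Y=\C^n$.

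If $X$ is compact, so is $Y$. The smooth convergence is then realized by diffeomorphisms $f_i:(M_i,\tilde g_i)\to Y$ whose bi-Lipschitz constants tend to $1$. The homeomorphisms $\psi^{-1}\circ f_i\circ\psi_i:M_i\to X$ are $2L$-bi-Lipschitz for large $i$. They are $o(1)$-approximations because $f_i\circ\psi_i$ converges to $\psi$. Since the argument applies to every subsequence, the conclusion holds for the whole sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
(a) By \cite{Mor}\cite{SY}, $M$ is biholomorphic to $\CP^n$, so $[\omega]=\lambda[\omega_{FS}]$. Since $\Ric\geq(n+1)\omega$, we have $\lambda\leq1$. By the theorems of Myers and Bishop-Gromov, $M\in\cK(n,v)$ with $v=v(n,\lambda_0)$. Let $L(M)$ be the infimum of the constants $L$ for which $F$ exists. For the first assertion it suffices to show that any sequence $M_i$ with $\lambda_i\to\lambda\geq\lambda_0$ has a subsequence on which $L(M_i)$ is bounded.

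Take $Y,f_i,\psi_i$ as in the previous proof. The K\"ahler manifold $Y$ is diffeomorphic to $\CP^n$, hence biholomorphic to it by Hirzebruch-Kodaira \cite{HK} and Yau \cite{Y}. Its volume is $\lambda^n\vol(\CP^n)$, so $[\omega_Y]=\lambda[\omega_{FS}]$. Moser's theorem, applied to the segment between these K\"ahler forms, gives a diffeomorphism $F_Y:Y\to\CP^n$ with $F_Y^*(\lambda\omega_{FS})=\omega_Y$.

The forms $\omega_i'=(\lambda/\lambda_i)(f_i)_*\tilde\omega_i$ converge smoothly to $\omega_Y$ and have the same volume as $\omega_Y$. Since $b_2(Y)=1$, they are cohomologous to $\omega_Y$ for large $i$. Moser's theorem now gives diffeomorphisms $\phi_i$ of $Y$, converging smoothly to the identity, with $\phi_i^*\omega_Y=\omega_i'$. The maps
$$F_i=F_Y\circ\phi_i\circ f_i\circ\psi_i$$
are uniformly bi-Lipschitz, and $F_i^*(\lambda_i\omega_{FS})=\omega_i$. This proves the first assertion.

Suppose now that $\lambda_i\to1$. By Hamilton's compactness theorem \cite{H}, a subsequence of the flows $g_i(t)$ of Lemma \ref{exist} converges smoothly for $0<t<T$ to a K\"ahler-Ricci flow $g_\infty(t)$. As above, the limit manifold is biholomorphic to $\CP^n$. The maximum principle for $\partial_tR=\Delta R+|\Ric|^2\geq\Delta R+R^2/n$ gives
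$$R(g_i(t))\geq\frac{n(n+1)}{1-(n+1)t}.$$
On the other hand, the average of $R(g_i(t))$ is $n(n+1)/(\lambda_i-(n+1)t)$. Hence equality holds for $g_\infty(t)$, and $|\Ric|^2=R^2/n$. It follows that $\tilde g_\infty(t)=g_\infty(t)/(1-(n+1)t)$ is K\"ahler-Einstein with constant $n+1$. By \cite{BM}, it is holomorphically isometric to $g_{FS}$.

Repeat the construction of $F_i$ with $\tilde g_i(\tau)$ and $\psi_{i,\tau}$ for a small fixed $\tau$. We can now take $F_Y$ to be an isometry. Proposition \ref{dist} gives $\limsup L(M_i)\leq\exp(C(\tau+(K\tau)^\delta))$. Letting $\tau\to0$, we get $L(M_i)\to1$ along the subsequence, which proves the second assertion.

\medskip

(b) By Bishop-Gromov, $\vol B(x,r)\geq vr^{2n}$ for all $x$ and $r$. So $r^{-2}g\in\cK(n,v)$ for every $r>0$. Applying Lemma \ref{exist} and scaling back, we obtain flows from $g$ which satisfy (\ref{hyp}) with constants $A$, $r^{-2}K$ and $r^2T$. By Chen's local curvature estimate \cite{Ch} and Shi's estimates, a sequence of them with $r\to\infty$ converges smoothly on compact subsets of $M\times[0,\infty)$ (cf. \cite{LT}). The limit is complete by (\ref{shi}), and it satisfies (\ref{hyp}) with $K=0$ and $T=\infty$.

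By (\ref{moser}) and Proposition \ref{dist}, the metrics $g_t$ are K\"ahler with K\"ahler form $\omega$, and $L^{-1}g\leq g_t\leq Lg$ for all $t$, where $L=L(n,v)$. By (\ref{shi}) and (\ref{speed}),
$$|\Rm(g_t)|\leq Ct^{-1},\qquad|\nabla^k_{g_t}\partial_tg_t|_{g_t}\leq C_kt^{-1-k/2}.$$
For $k\geq1$ the last bound is integrable on $[1,\infty)$. Let $\Gamma_t$ denote the Christoffel symbols of $g_t$ in a fixed relatively compact chart. The tensor $\partial_t\Gamma_t$ is a contraction of $\nabla_{g_t}\partial_tg_t$. Its $k$-th coordinate derivatives are therefore linear in the tensors $\nabla^j_{g_t}\partial_tg_t$, $1\leq j\leq k+1$, with coefficients controlled by the derivatives of $\Gamma_t$ of order less than $k$. By induction on $k$, all derivatives of $\Gamma_t$, and hence of $g_t$, are bounded uniformly in $t\geq1$.

Thus $g_t$ converges smoothly on compact sets, along a sequence $t\to\infty$, to a flat K\"ahler metric $g_\infty$ with K\"ahler form $\omega$ and $L^{-1}g\leq g_\infty\leq Lg$. This metric is complete and has maximal volume growth. So, with its own complex structure, $(M,g_\infty)$ is holomorphically isometric to $\C^n$. We take $F$ to be this isometry.
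\end{proof}

\begin{remark}
Our argument does not determine the best constants. In particular, we do not know whether $F$ in Theorem \ref{model} (a) can be chosen so that $g\leq F^*g_{FS}$. Such a map would account for the diameter and volume comparison theorems of \cite{LW} at the same time.
\end{remark}

\end{document}
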